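# The gap between Neumann and Dirichlet eigenvalues grows uniformly in the domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_k$ and $\lambda_k$ be the Neumann and Dirichlet eigenvalues of the Laplacian on a domain $\Omega\subset\mathbb R^d$. For $d\ge3$ we prove that $\mu_{k+\lceil ck^\alpha\rceil}<\lambda_k$ for all $k$, where $c,\alpha>0$ depend on $d$ only. In particular, the inequality $\mu_{k+d}\le\lambda_k$ conjectured by Levine and Weinberger holds on every domain for $k\ge k_0(d)$. For convex domains in any dimension $d\geq 2$ we obtain the optimal exponent $\alpha=1-1/d$, which answers a question of Levine and Weinberger. The same exponent is obtained for Lipschitz domains, with $c$ depending on $\Omega$. The proofs count the negative squares of a compression of the Weyl function.

**Contents.** 1. Introduction. 2. Preliminaries. 3. The compressed Weyl function. 4. General domains. 5. Convex and Lipschitz domains.

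## 1. Introduction

Neumann and Dirichlet eigenvalues have been compared for about seventy years (see [2, 3, 6, 7, 10, 11, 12, 13] and the references there). We call a non-empty open set $\Omega\subset\mathbb R^d$, $d\ge2$, *admissible* if it has finite measure and the embedding $H^1(\Omega)\subset L^2(\Omega)$ is compact. Every bounded Lipschitz domain is admissible. Let $0=\mu_1\le\mu_2\le\dots$ and $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of its Neumann and Dirichlet Laplacians.

Payne [11] proved $\mu_{k+2}<\lambda_k$ for smooth convex planar domains. Levine and Weinberger [10] proved $\mu_{k+d}\le\lambda_k$ for convex domains in $\mathbb R^d$. Two problems go back to their paper. The first is whether this inequality holds without convexity. The second is whether, for convex domains, the shift $d$ can be replaced by a larger one depending only on $d$ and $k$.

Friedlander [7] and Filonov [2] proved $\mu_{k+1}<\lambda_k$ for general domains, and Rohleder [12] proved $\mu_{k+2}\le\lambda_k$ for simply connected planar ones. Growing shifts were studied by Filonov and Safarov [3] and by Freitas and Gama [6]. They obtain a shift $c(\Omega)k^{1-3/d}$ for Lipschitz domains when $d\ge4$. For domains with two-term Weyl asymptotics, [6] gives a shift of order $k^{1-1/d}$ for $k\ge k_0(\Omega)$, and proposes this as the right order in general. To our knowledge, no shift larger than $1$ was known uniformly over all domains, and no unbounded shift was known uniformly over convex ones.

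The paper has two parts. The first, Section 4, concerns arbitrary domains. Put
$$\alpha_d=\frac{(d-2)(d^2-d-4)}{d^2(d+2)},$$
so that $\alpha_3=2/45$, $\alpha_4=1/6$, and $\alpha_d\to1$ as $d\to\infty$.

**Theorem 1.1.** *Let $d\ge3$ and $0<\alpha<\alpha_d$. There is $c=c(d,\alpha)>0$ such that for every admissible $\Omega\subset\mathbb R^d$*
$$\mu_{k+\lceil ck^\alpha\rceil}<\lambda_k,\qquad k\ge1 .$$
*In particular, there is $k_0(d)$ such that $\mu_{k+d}<\lambda_k$ for all admissible $\Omega$ and all $k\ge k_0(d)$.*

The second part, Section 5, gives the optimal order under geometric assumptions.

**Theorem 1.2.** *Let $d\ge2$. The inequality*
$$\mu_{k+\lceil ck^{1-1/d}\rceil}<\lambda_k,\qquad k\ge1,$$
*holds:*

(i) *for every bounded convex domain, with $c=c(d)>0$;*

(ii) *for every bounded Lipschitz domain, with $c=c(\Omega)>0$.*

*The exponent $1-1/d$ cannot be increased.*

Part (i) settles the second problem of Levine and Weinberger up to the value of the constant. Theorem 1.1 settles the first for all but finitely many $k$ when $d\ge3$. We do not treat the remaining values of $k$, and we have no analogue of Theorem 1.1 in the plane.

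Our approach resembles the method of Granovskyi, Malamud and Neidhardt [8] for quantum graphs. They compare a realization with the decoupled Dirichlet one, and read off its number of negative eigenvalues from a matrix $CD^*-DM(0)D^*$ built from the Weyl function $M$ [8, Section 6.2]. For a domain, the Weyl function is the Dirichlet-to-Neumann map up to sign. We compress it to the scattering states of the surrounding space, whose directions play the role of the leads.

This is done in Section 3. The use of plane waves is due to Friedlander [7]. The resulting traceless operator on the sphere goes back to Safarov [13] and to [3]; see also [1]. What is new here is the estimation of its negative index. In Section 4 we use Fourier restriction theory, and in Section 5 we test the operator on waves reflected by the boundary.

**Notation.** We write $\chi$ for the indicator function of $\Omega$, and $\hat f(\eta)=\int e^{-i\eta\cdot x}f(x)\,dx$. The unit sphere is $\mathbb S$, with surface measure $d\omega$. For subsets of hypersurfaces, $|\cdot|$ is the $(d-1)$-dimensional Hausdorff measure. For an operator $T$, the operator, trace and Hilbert–Schmidt norms are $\|T\|$, $\|T\|_1$ and $\|T\|_2$, and $\kappa_-(T)$ is the number of negative eigenvalues. Unless stated otherwise, $c,C>0$ depend only on $d$ and on a fixed exponent $q$.

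## 2. Preliminaries

### 2.1. Counting functions

Put
$$N_\Omega(\lambda)=\#\{j:\lambda_j\le\lambda\},\qquad G_\Omega(\lambda)=\#\{j:\mu_j<\lambda\}-N_\Omega(\lambda).$$
Since $N_\Omega(\lambda_k)\ge k$,
$$\mu_{k+p}<\lambda_k\quad\text{for all integers }0\le p\le G_\Omega(\lambda_k).\tag{2.1}$$
Replacing $\Omega$ by $\sqrt\lambda\,\Omega$ reduces the study of both functions to $\lambda=1$.

### 2.2. Fourier analysis on the sphere

For $g\in L^2(\mathbb S)$ let
$$(Eg)(x)=\int_{\mathbb S}e^{i\omega\cdot x}g(\omega)\,d\omega .$$
Then $-\Delta Eg=Eg$. If $g$ is smooth, then $Eg$ and its derivatives decay faster than any power of $|x|$ in every closed cone that misses $\pm\operatorname{supp}g$. This follows by non-stationary phase.

By rotation invariance and the substitution $|\eta|=2\sin(\phi/2)$, where $\phi$ is the angle between $\omega$ and $\omega'$, we have for $f\ge0$
$$\iint f(\omega-\omega')\,d\omega\,d\omega'=c_d\int_{|\eta|<2}f(\eta)\,|\eta|^{-1}(4-|\eta|^2)^{(d-3)/2}\,d\eta.\tag{2.2}$$

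The only deep result we use is Tao's bilinear restriction theorem for elliptic surfaces [15, Theorem 1.1 and Section 9]. We need it in the form given by the parabolic rescaling of [16]; for the sphere see also [5, Section 5].

**Theorem 2.1** (Tao). *Let $d\ge3$ and $\frac{d+2}{d}<r<\frac{d+1}{d-1}$. There are $s_0\in(0,1)$ and $C$ with the following property. Let $0<\delta\le2s_0$, and let $g_1,g_2\in L^2(\mathbb S)$ be supported in sets $U_1,U_2$ of diameter at most $\delta/8$. Suppose $\delta/4\le|\omega_1-\omega_2|\le3\delta$ for all $\omega_j\in U_j$. Then*
$$\|Eg_1\,Eg_2\|_{L^r(\mathbb R^d)}\le C\delta^{\,d-1-(d+1)/r}\|g_1\|\,\|g_2\|.$$

We take $s_0$ to be a power of $2$.

## 3. The compressed Weyl function

### 3.1. The operator $T$

On $H^1(\Omega)$ consider the form
$$\mathfrak t[u,v]=\int_\Omega(\nabla u\cdot\nabla\bar v-u\bar v)\,dx .$$
Define a self-adjoint operator $T$ in $L^2(\mathbb S)$ by $(Tg,h)=\mathfrak t[Eg,Eh]$. Since $\omega\cdot\omega'-1=-\frac12|\omega-\omega'|^2$, its kernel is
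$$T(\omega,\omega')=-\tfrac12|\omega-\omega'|^2\,\hat\chi(\omega-\omega').\tag{3.1}$$

Suppose for a moment that $\Omega$ is smooth and $1$ is not a Dirichlet eigenvalue. Green's formula then gives $T=-DM(1)D^*$, where $-M$ is the Dirichlet-to-Neumann map and $D^*g=Eg|_{\partial\Omega}$. Thus $T$ is the counterpart of the matrix used in [8]. The definition by forms avoids both assumptions.

For $\Sigma\subset\mathbb S$ put $T_\Sigma=1_\Sigma T1_\Sigma$. From now on
$$\kappa:=\kappa_-(T).$$

**Proposition 3.1.** *Let $\Omega$ be admissible. Then:*

(i) *$G_\Omega(1)\ge\kappa$;*

(ii) *for every measurable $\Sigma$, the operator $T_\Sigma$ is of trace class and $\operatorname{tr}T_\Sigma=0$;*

(iii) *$\kappa\ge1$, and*
$$\|T_\Sigma\|_1\le2\kappa\|T_\Sigma\|,\qquad \|T_\Sigma\|_1^2\le4\kappa\|T_\Sigma\|_2^2.\tag{3.2}$$

*Proof.* (i) We follow [2]. Let $X$ be the span of the Dirichlet eigenfunctions with $\lambda_j\le1$. Let $Z$ be the image under $E$ of a finite-dimensional subspace on which $T$ is negative definite. The form $\mathfrak t$ is non-positive on $X$ and negative definite on $Z$. Also $\mathfrak t[X,Z]=0$, because $X\subset H_0^1(\Omega)$ and the elements of $Z$ solve $-\Delta u=u$. Hence $X\cap Z=\{0\}$.

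Suppose $\dim(X\oplus Z)>\#\{j:\mu_j<1\}$. Then some non-zero $u\in X\oplus Z$ is orthogonal to all Neumann eigenfunctions with $\mu_j<1$, so $\mathfrak t[u,u]\ge0$. It follows that $u\in X$ and $\mathfrak t[u,u]=0$. Thus $u$ is a Neumann eigenfunction with eigenvalue $1$ that lies in $H^1_0(\Omega)$. Its extension by zero is an $L^2$ solution of $-\Delta u=u$ on $\mathbb R^d$, and so it vanishes. This is a contradiction.

(ii) The maps $g\mapsto Eg$ and $g\mapsto\nabla Eg$ from $L^2(\Sigma)$ to $L^2(\Omega)$ are Hilbert–Schmidt. Both have squared Hilbert–Schmidt norm $|\Sigma||\Omega|$. So $T_\Sigma$ is the difference of two non-negative operators with the same finite trace.

(iii) Since $\hat\chi(0)>0$, we have $T\ne0$, and (ii) gives $\kappa\ge1$. By (ii), $\|T_\Sigma\|_1$ is twice the sum of the moduli of the negative eigenvalues of $T_\Sigma$. There are at most $\kappa$ of these. This gives the first inequality in (3.2), and the Cauchy–Schwarz inequality gives the second. ∎

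### 3.2. A decoupling estimate for the Dirichlet operator

The next lemma is a standard bracketing argument. It uses a finite-codimension comparison, like the Bargmann estimate in [8, Section 5.3]. Tile $\mathbb R^d$ by unit cubes, and call a cube $Q$ *dense* if $|Q\cap\Omega|>1/2$.

**Lemma 3.2.** *$N_\Omega(1)$ is at most the number of dense cubes. In particular, $N_\Omega(\lambda)\le2|\Omega|\lambda^{d/2}$.*

*Proof.* Let $u\in H_0^1(\Omega)$, extended by zero, have mean zero on every dense cube. On every other cube, $|\int_Qu|^2\le\frac12\int_Q|u|^2$ by the Cauchy–Schwarz inequality. The Poincaré inequality therefore gives $\int_Q|\nabla u|^2\ge\frac{\pi^2}{2}\int_Q|u|^2$ on all cubes. Since $\pi^2/2>1$, the min-max principle proves the claim. ∎

## 4. General domains

### 4.1. Framework

In this section $d\ge3$ and $\Omega$ is admissible. Fix $q$ with
$$\frac{d+1}2<q<\frac{d+2}2 .$$
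Then $q>2$, and Theorem 2.1 applies with $r=q/(q-1)$.

For $0<s\le s_0$ let $\Sigma(\theta,s)$ be the spherical cap with centre $\theta$ and Euclidean diameter $s$. Put
$$\tau(s)=\sup_\theta\|T_{\Sigma(\theta,s)}\|_1\le\|T\|_1<\infty .$$
For a radial function $m$ on $\mathbb R^d$, let $T^m$ be the operator in $L^2(\mathbb S)$ with kernel $m(\omega-\omega')T(\omega,\omega')$.

**Lemma 4.1.** *Let $0<\varepsilon<t\le s_0$, $\delta>0$ and $L\ge1$. Let $m$ be smooth and radial, with $0\le m\le1$ and*
$$\operatorname{supp}m\subset\{\delta/2\le|\eta|\le2\delta\}\cap\{|\eta|\le t-\varepsilon\}.$$
*Assume that the inverse Fourier transform of $|\eta|^2m$ has $L^1$ norm at most $L\delta^2$. Put $e=\int m|\hat\chi|^2d\eta$. Then:*

(i) $\|T^m\|\le CL\,\delta^{(d+1)/q}e^{1/q}$;

(ii) $e\le C\varepsilon^{1-d}\delta^{-3}\,\tau(t)\,\|T^m\|$;

(iii) $\|T^m\|^{q-1}\le CL^q\varepsilon^{1-d}\delta^{d-2}\,\tau(t)$.

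*Proof.* We may assume $m\not\equiv0$, so that $\delta\le2s_0$.

(i) Define $w$ by $\hat w=-\frac12|\eta|^2m\hat\chi$. By (3.1),
$$(T^mg,h)=\int_{\mathbb R^d} w\,Eg\,\overline{Eh}\,dx .$$
Since $0\le\chi\le1$, we have $\|w\|_\infty\le L\delta^2$. By Plancherel's theorem, $\|w\|_{L^2}^2\le C\delta^4e$. As $q>2$, interpolation gives
$$\|w\|_{L^q}\le CL\delta^2e^{1/q}.$$

Partition $\mathbb S$ into sets $U_j$ of diameter at most $\delta/8$, so that each lies within distance $2\delta$ of at most $C$ others. A pair $(U_j,U_l)$ contributes to $(T^mg,h)$ only if it contains two points at a distance in $[\delta/2,2\delta]$. Every such pair satisfies the hypotheses of Theorem 2.1. Moreover,
$$d-1-\frac{d+1}r=\frac{d+1}q-2 .$$
By Hölder's inequality and Theorem 2.1,
$$|(T^mg,h)|\le C\|w\|_{L^q}\,\delta^{(d+1)/q-2}\sum_{(j,l)}\|1_{U_j}g\|\,\|1_{U_l}h\|,$$
where the sum runs over the contributing pairs. By the Cauchy–Schwarz inequality this sum is at most $C\|g\|\|h\|$. This proves (i).

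(ii) For $\Sigma=\Sigma(\theta,t)$ we have
$$\iint_{\Sigma\times\Sigma}m(\omega-\omega')|T(\omega,\omega')|^2\,d\omega\,d\omega'=\operatorname{tr}(T_\Sigma T^m)\le\tau(t)\|T^m\|.$$
The cap $\Sigma$ has geodesic radius $\arcsin(t/2)$. If $|\omega-\omega'|\le t-\varepsilon$, it therefore contains both points whenever $\theta$ is within geodesic distance $\varepsilon/2$ of their midpoint. Averaging over $\theta$ gives
$$c\,\varepsilon^{d-1}\iint_{\mathbb S\times\mathbb S}m|T|^2\le\tau(t)\|T^m\|.$$
By (3.1) and (2.2), the double integral is at least $c\delta^3e$.

(iii) Raise (i) to the power $q$ and insert (ii). ∎

### 4.2. Uniform growth of the gap

Now we state the main result of the section.

**Theorem 4.2.** *Let $d\ge3$ and $0<\alpha<\alpha_d$. There is $c=c(d,\alpha)>0$ such that for every admissible $\Omega\subset\mathbb R^d$ and every $\lambda>0$*
$$G_\Omega(\lambda)\ge c\,N_\Omega(\lambda)^\alpha .$$

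*Proof.* The idea is as follows. By (3.2), few negative eigenvalues force the trace norm to be comparable with the operator norm. By Lemma 4.1, the operator norm is bounded by a power less than one of the trace norm. So the trace norm is bounded in terms of $\kappa$ alone. This controls $\hat\chi$ at low frequencies, and hence the number of dense cubes.

Take $\lambda=1$. Fix a smooth radial function $\psi$, supported in $\{1/2\le|\eta|\le2\}$, with $0\le\psi\le1$ and $\sum_\delta\psi(\eta/\delta)=1$ for $\eta\neq0$. Here and below $\delta$ runs over the powers of $2$.

*Step 1. A bound for the trace norm.* Let $s_0/2\le s<t\le s_0$ and $\varepsilon=(t-s)/2$. Let $\varphi$ be the convolution of the indicator function of $\{|\eta|\le s+\varepsilon/2\}$ with a standard radial mollifier of radius $\varepsilon/2$. Then $\varphi=1$ for $|\eta|\le s$ and $\varphi=0$ for $|\eta|\ge t-\varepsilon$. Its inverse Fourier transform has $L^1$ norm at most $C\varepsilon^{-d}$.

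The functions $m_\delta=\varphi\,\psi(\cdot/\delta)$ therefore satisfy the hypotheses of Lemma 4.1 with $L=C\varepsilon^{-d}$. They vanish for $\delta>2s_0$. For a cap $\Sigma$ of diameter $s$,
$$T_\Sigma=\sum_\delta1_\Sigma T^{m_\delta}1_\Sigma,$$
with convergence in the Hilbert–Schmidt norm.

Put $\vartheta=1/(q-1)<1$. Since $d>2$, the bounds of Lemma 4.1(iii) can be summed over $\delta$. This gives
$$\|T_\Sigma\|\le C(t-s)^{-A}\tau(t)^\vartheta$$
with $A=A(d,q)$. By (3.2),
$$\tau(s)\le C\kappa\,(t-s)^{-A}\,\tau(t)^\vartheta .$$

Apply this along the sequence $t_j=s_0(1-2^{-j-1})$, $j\ge0$. For every $n$,
$$\tau(s_0/2)\le\|T\|_1^{\vartheta^n}\prod_{j<n}\big(C\kappa\,2^{Aj}\big)^{\vartheta^j}.$$
As $n\to\infty$, the first factor tends to $1$, and we obtain
$$\tau(s_0/2)\le C\kappa^{(q-1)/(q-2)}.\tag{4.1}$$

*Step 2. A bound for $\hat\chi$.* For $\delta\le s_0/8$ apply Lemma 4.1 with $m=\psi(\cdot/\delta)$, $t=s_0/2$, $\varepsilon=s_0/4$ and $L=C$. Parts (ii) and (iii), together with (4.1), give
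$$\int\psi(\eta/\delta)|\hat\chi|^2d\eta\le CB\delta^{-\gamma},\qquad B:=\kappa^{q/(q-2)},\quad\gamma:=3-\frac{d-2}{q-1}.$$
Here $B\ge1$ and $1<\gamma<3\le d$. Consequently
$$\int_{\delta/2\le|\eta|\le\delta}|\hat\chi|^2d\eta\le CB\delta^{-\gamma},\qquad\delta\le s_0/8.\tag{4.2}$$

*Step 3. Counting the dense cubes.* Fix a Schwartz function $\phi\ge0$ such that $\phi\ge1$ on $[-1,1]^d$ and $\operatorname{supp}\hat\phi\subset\{|\eta|\le s_0/8\}$. The function $\rho=\phi*\chi$ exceeds $1/2$ on every dense cube.

Write $\rho=\rho_0+\rho_1$, where $\hat\rho_0=\hat\rho\,1_{\{|\eta|\le\delta_*\}}$ and $\delta_*\le s_0/8$ is a power of $2$. By (4.2) and the Cauchy–Schwarz inequality,
$$\|\rho_0\|_\infty\le C\sum_{\delta\le\delta_*}(B\delta^{d-\gamma})^{1/2}\le C(B\delta_*^{d-\gamma})^{1/2}.$$
By (4.2) and Plancherel's theorem,
$$\|\rho_1\|_{L^2}^2\le CB\delta_*^{-\gamma}.$$

We can choose $\delta_*\ge cB^{-1/(d-\gamma)}$ so that $\|\rho_0\|_\infty\le1/4$. Then $|\rho_1|\ge1/4$ on every dense cube. By Lemma 3.2,
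$$N_\Omega(1)\le16\|\rho_1\|_{L^2}^2\le CB^{d/(d-\gamma)}.$$
By Proposition 3.1(i),
$$G_\Omega(1)\ge\kappa\ge c\,N_\Omega(1)^{\alpha(q)},\qquad\alpha(q)=\frac{q-2}{q}\cdot\frac{d-\gamma}{d}.$$
As $q\uparrow(d+2)/2$, we have $\gamma\to1+4/d$ and $\alpha(q)\to\alpha_d$. This proves the theorem. ∎

Theorem 1.1 follows from Theorem 4.2 and (2.1).

**Remark 4.3.** For $d\ge4$, Lemma 4.1(i) holds with $q=(d+1)/2>2$ by the Stein–Tomas theorem. So Theorem 4.2, with a smaller exponent, does not need Theorem 2.1 in these dimensions. For $d=2$ the range $2<q<(d+2)/2$ is empty, and the argument gives nothing. We do not expect $\alpha_d$ to be optimal.

## 5. Convex and Lipschitz domains

In this section $d\ge2$ and $\Omega$ is a bounded Lipschitz domain. We write $x=(x',x_d)$, in orthonormal coordinates to be chosen later, and put
$$\Sigma=\{\omega\in\mathbb S:\omega_1\ge1/2\}.$$
We shall use the second inequality in (3.2).

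### 5.1. The Hilbert–Schmidt norm

**Lemma 5.1.** *We have:*

(i) *$\|T_\Sigma\|_2^2\le C|\partial\Omega|$;*

(ii) *if $\Omega\subset\{|x_d|\le h\}$, then $\|T_\Sigma\|_2^2\le Ch|\Omega|$.*

*Proof.* The set $\Sigma$ has diameter $\sqrt3<2$. So (3.1) and (2.2) give
$$\|T_\Sigma\|_2^2\le C\int_{|\eta|\le2}|\eta|^3|\hat\chi|^2d\eta .$$

(i) For $|\eta|\le2$ we have $|\eta|^3\le C\sum_j|e^{i\eta_j}-1|^2$. By Plancherel's theorem, the integral is at most $C\sum_j|\Omega\,\triangle\,(\Omega+e_j)|\le C|\partial\Omega|$.

(ii) Let $\ell(x')\le2h$ be the length of the section of $\Omega$ above $x'$. For each fixed $\eta_d$, Plancherel's theorem in $\eta'$ gives
$$\int|\hat\chi(\eta',\eta_d)|^2d\eta'\le C\int\ell(x')^2dx'\le Ch|\Omega|.$$
Integrate over $|\eta_d|\le2$. ∎

### 5.2. The trace norm

Let $b\not\equiv0$ be a real smooth function with compact support in $\{y\in\mathbb R^{d-1}:y_1>1/2,\ |y|<1\}$. Put
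$$\zeta(y)=\sqrt{1-|y|^2},\qquad\sigma=\min_{\operatorname{supp}b}\zeta>0.$$
Consider a wave and its mirror image,
$$A_\pm(x)=\int b(y)\,e^{i(x'\cdot y\pm x_d\zeta(y))}dy .$$
Then $A_\pm=Ea_\pm$, where $a_\pm$ is real, smooth and supported in $\Sigma\cap\{\pm\omega_d\ge\sigma\}$.

The four sets $\pm\operatorname{supp}a_+$ and $\pm\operatorname{supp}a_-$ are pairwise disjoint. So $A_+\overline{A_-}$ is a Schwartz function, and so is
$$W:=\nabla A_+\cdot\nabla\overline{A_-}-A_+\overline{A_-}=\tfrac12\Delta(A_+\overline{A_-}).$$
By Plancherel's theorem,
$$\int A_+\overline{A_-}(x',t)\,dx'=(2\pi)^{d-1}\int b^2e^{2it\zeta}dy.$$
Differentiating in $t$, we obtain
$$\int W(x',t)\,dx'=-2(2\pi)^{d-1}\int b^2\zeta^2e^{2it\zeta}dy,\tag{5.1}$$
$$\Big|\int_{x_d<0}W\,dx\Big|=(2\pi)^{d-1}\int b^2\zeta\,dy=:\beta>0.\tag{5.2}$$

Put
$$F(x)=\int_\Omega W(z-x)\,dz.$$
Call a Borel set $\Gamma\subset\mathbb R^d$ *flat* if $|x_d-z_d|\le\frac\sigma2|x-z|$ for all $x,z\in\Gamma$.

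**Proposition 5.2.** *There is $c(b)>0$ such that for every flat set $\Gamma$*
$$G_\Omega(1)\ge c(b)\,\|T_\Sigma\|_2^{-2}\Big(\int_\Gamma|F|\,d\mathcal H^{d-1}\Big)^2.$$

*Proof.* We may assume that $\Gamma$ is bounded. Define $R_\pm:L^2(\mathbb S)\to L^2(\Gamma)$ by $R_\pm g=E(a_\pm g)|_\Gamma$. The operator $R_\pm R_\pm^*$ has kernel $E(a_\pm^2)(x-z)$.

By flatness, the direction of $x-z$ stays at distance at least $\sigma/2$ from $\operatorname{supp}a_\pm$ and from $-\operatorname{supp}a_\pm$. So this kernel is bounded by $C(b)(1+|x-z|)^{-d}$. Moreover, $\Gamma$ lies in the graph of a $1$-Lipschitz function. Schur's test therefore gives $\|R_\pm\|\le C(b)$.

Let $g_x^\pm(\omega)=a_\pm(\omega)e^{-i\omega\cdot x}$. Then $Eg^\pm_x=A_\pm(\cdot-x)$, and so $F(x)=(T_\Sigma g_x^+,g_x^-)$. Let $\nu_j$ be the eigenvalues of $T_\Sigma$, with orthonormal eigenfunctions $\phi_j$. Then
$$F=\sum_j\nu_j\,\overline{R_+\phi_j}\;R_-\phi_j\quad\text{on }\Gamma.$$
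Hence $\int_\Gamma|F|\le C(b)\|T_\Sigma\|_1$. Now apply (3.2) and Proposition 3.1(i). ∎

### 5.3. The optimal order of the gap

**Theorem 5.3.** *Let $d\ge2$ and $\lambda>0$. Then:*

(i) *for every bounded convex domain, $G_\Omega(\lambda)\ge c(d)\,|\partial\Omega|\,\lambda^{(d-1)/2}$;*

(ii) *for every bounded Lipschitz domain, $G_\Omega(\lambda)\ge c(\Omega)\,\lambda^{(d-1)/2}$.*

*Proof.* Fix a function $b$ as above, depending only on $d$. For a unit vector $n$ put $H_n=\{z:z\cdot n<0\}$. By (5.2) and continuity there is $\varepsilon\in(0,\sigma/4]$ such that
$$\Big|\int_{H_n}W\Big|\ge\tfrac34\beta\quad\text{whenever }|n-e_d|\le\varepsilon.\tag{5.3}$$
Since $W$ decays rapidly, there is $L=L(d)$ such that
$$\int_{H_n\setminus B(-Ln,L)}|W|\le\tfrac14\beta\quad\text{for all }n.\tag{5.4}$$

For (i), take $\lambda=1$, and let $r$ be the inradius of $\Omega$.

(i)₁ *Suppose $r\ge2L$.* Let $\Gamma_0$ be the set of points of $\partial\Omega$ that lie on the boundary of an open ball of radius $r/2$ contained in $\Omega$. We recall the proof of the known bound
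$$|\Gamma_0|\ge2^{1-d}|\partial\Omega|.$$

Place the origin at the centre of an inscribed ball. The compact convex set $K=\{z:B(z,r/2)\subset\Omega\}$ contains $\frac12\Omega$. Each $z\in\partial K$ is at distance exactly $r/2$ from some $x\in\Gamma_0$, and $z$ is the point of $K$ nearest to $x$. The nearest-point map onto $K$ is $1$-Lipschitz. Surface area is monotone under inclusion of convex bodies. Hence $|\Gamma_0|\ge|\partial K|\ge2^{1-d}|\partial\Omega|$.

Each $x\in\Gamma_0$ has a unique outer normal $n(x)$. Cover $\mathbb S$ by boundedly many sets of diameter $\varepsilon$. After a rotation of $\Omega$, the set
$$\Gamma=\{x\in\Gamma_0:|n(x)-e_d|\le\varepsilon\}$$
has measure at least $c|\partial\Omega|$.

For $x,z\in\Gamma$, convexity gives $(z-x)\cdot n(x)\le0$ and $(x-z)\cdot n(z)\le0$. So $|x_d-z_d|\le\varepsilon|x-z|$, and $\Gamma$ is flat. For $x\in\Gamma$ and $n=n(x)$ we have
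$$B(-Ln,L)\subset\Omega-x\subset H_n.$$
Hence $|F(x)|\ge\beta/2$, by (5.3) and (5.4). Proposition 5.2 and Lemma 5.1(i) now give $G_\Omega(1)\ge c|\partial\Omega|$.

(i)₂ *Suppose $r<2L$.* By Steinhagen's theorem [14], the minimal width of $\Omega$ is at most $(d+1)r$. So we may assume that $\Omega\subset\{|x_d|\le h\}$, where
$$h=\tfrac12(d+1)r\le(d+1)L.$$
The divergence theorem, applied with the origin at the centre of an inscribed ball, gives $|\Omega|\ge r|\partial\Omega|/d$.

In this case we use a second function $b$, again depending only on $d$, supported where $\zeta\le\big(2(d+1)L\big)^{-1}$. For the corresponding $W$, formula (5.1) gives
$$-\operatorname{Re}\int W(x',t)\,dx'\ge c,\qquad|t|\le h.$$
The hyperplane $\Gamma=\{x_d=0\}$ is flat. By Fubini's theorem, $\big|\int_\Gamma F\big|\ge c|\Omega|$. Proposition 5.2 and Lemma 5.1(ii) give
$$G_\Omega(1)\ge c|\Omega|/h\ge c|\partial\Omega|.$$

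(ii) We return to the first function $b$. At almost every $x\in\partial\Omega$ the boundary has a tangent plane, with outer normal $n(x)$. At such a point, the indicator function of $R(\Omega-x)$ tends to that of $H_{n(x)}$ in $L^1_{\rm loc}$ as $R\to\infty$. There is also $\varrho(x)>0$ such that
$$|(z-x)\cdot n(x)|\le\varepsilon|z-x|\quad\text{for }z\in\partial\Omega\cap B(x,\varrho(x)).$$

After a rotation, we can choose a set $\Gamma$ of such points with $|\Gamma|>0$, with $|n(x)-e_d|\le\varepsilon$ on $\Gamma$, and with $\operatorname{diam}\Gamma<\inf_\Gamma\varrho$. Since $2\varepsilon\le\sigma/2$, this set is flat, and so are its dilates.

Let $F_R$ be the function $F$ for the domain $R\Omega$. For $x\in\Gamma$ we have $F_R(Rx)\to\int_{H_{n(x)}}W$. By (5.3) and Fatou's lemma,
$$\liminf_{R\to\infty}R^{1-d}\int_{R\Gamma}|F_R|\ge\tfrac34\beta|\Gamma|.$$
Apply Proposition 5.2 and Lemma 5.1(i) to $R\Omega$, with $R=\sqrt\lambda$. This gives
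$$\liminf_{\lambda\to\infty}\lambda^{-(d-1)/2}G_\Omega(\lambda)\ge c\,|\Gamma|^2/|\partial\Omega|>0.$$
For $\lambda$ in a bounded range, use $G_\Omega(\lambda)\ge1$ from Proposition 3.1. ∎

**Corollary 5.4.** *Let $\Omega$ be a bounded convex domain, and put $I=|\partial\Omega|/|\Omega|^{1-1/d}$. Then, with $c=c(d)>0$,*
$$\mu_{k+\lceil cIk^{1-1/d}\rceil}<\lambda_k,\qquad k\ge1 .$$

*Proof.* Lemma 3.2 gives $\lambda_k^{d/2}\ge k/(2|\Omega|)$. Combine this with Theorem 5.3(i) and (2.1). ∎

*Proof of Theorem 1.2.* Part (i) follows from Corollary 5.4 and the isoperimetric inequality. Part (ii) follows in the same way from Theorem 5.3(ii).

For the cube $(0,\pi)^d$, the Neumann and Dirichlet eigenvalues are the numbers $|n|^2$ with $n\in\mathbb Z_{\ge0}^d$ and $n\in\mathbb Z_{>0}^d$, respectively. So $\mu_{k+p}<\lambda_k$ implies that $p$ is at most the number of lattice points with $|n|^2<\lambda_k$ and a vanishing coordinate. This number is $O(\lambda_k^{(d-1)/2})=O(k^{1-1/d})$. ∎

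**Remark 5.5.** Hatcher [9] showed that, for convex domains, the number of Neumann eigenvalues below $\lambda_1$ is comparable to $I^d$, as suggested for general domains in [4]. For convex domains $\lambda_1$ is comparable to $(|\partial\Omega|/|\Omega|)^2$. So Theorem 5.3(i) at $\lambda=\lambda_1$ recovers his lower bound, and extends it to all energies.
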